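\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}

\title[Monotone Hamiltonian circle actions]{Monotone Hamiltonian circle actions: from quantum cohomology to bounded Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D20, 53D45, 14J45}
\keywords{Betti numbers, circle actions, index, monotone symplectic manifolds, shift operators.}

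\begin{document}

\begin{abstract}
We prove that a compact positive monotone symplectic manifold admitting a Hamiltonian circle action with isolated fixed points has Betti numbers bounded in terms of its dimension alone. Nothing is assumed about the weights or the index. This is a symplectic counterpart, for Betti numbers, of the boundedness theorem of Koll\'ar, Miyaoka and Mori, and it answers a question of Konstantis, Sabatini and Zoller. The proof uses the quantum cohomology of the quotients of the manifold by finite subgroups of the circle. Its algebraic structure bounds the number of critical values of the moment map, and its Hodge theory bounds the number of fixed points above each of them.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{Motivation}
Let $(\M,\omega)$ be a compact, connected symplectic manifold of dimension $2n$, endowed with a Hamiltonian circle action with isolated fixed points. Its odd Betti numbers vanish, and the entries of
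\[
\mathbf b=(b_0(\M),b_2(\M),\dots,b_{2n}(\M))
\]
add up to the number of fixed points. One would like to know which vectors $\mathbf b$ occur, and how they depend on the \emph{index} $\mathbf{k_0}$, the divisibility of the first Chern class $c_1$.

The index is at most $n+1$ \cite{Sa}, and relations between $\mathbf{k_0}$ and $\mathbf b$ were found in \cite{GHS}. Bringmann, Caviedes Castro, Sabatini and Schwagenscheidt \cite{BCSS} derived further relations from the rigidity of elliptic genera, for toric actions and for maximal index. These results are modelled on Fano manifolds, and they constrain the shape of $\mathbf b$. For Fano manifolds its size is constrained too: by the theorem of Koll\'ar, Miyaoka and Mori \cite{KMM}, their Betti numbers are bounded in each dimension.

The symplectic analogue of the Fano condition is that $(\M,\omega)$ be \emph{positive monotone}, that is, $c_1=[\omega]$ after rescaling. Konstantis, Sabatini and Zoller \cite[Question (D)]{KSZ} ask whether the Euler characteristic of a positive monotone Hamiltonian torus space with isolated fixed points is bounded in each dimension. The answer is positive for toric actions \cite{He,LZ}, for GKM actions in dimension six \cite{CK}, and for tall complexity one spaces \cite{CSS}. For GKM$_3$ actions, the Chern numbers are bounded in \cite{KSZ} in terms of the dimension and the Euler characteristic. Holmes \cite{Ho} studies GKM actions by means of Gromov--Witten theory. All of these works need a torus of rank at least two.

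\subsection{From the dimension to the Betti numbers}
Our main result answers the question in general.

\begin{thm}\label{main}
For every $n$ there is a constant $C(n)$ with the following property. Let $(\M,\omega)$ be a compact, connected, positive monotone symplectic manifold of dimension $2n$, endowed with a Hamiltonian circle action with isolated fixed points. Then
\[
|\M^{S^1}|=\chi(\M)=\sum_{j=0}^n b_{2j}(\M)\le C(n).
\]
\end{thm}

The same holds for torus actions with isolated fixed points, since a generic subcircle has the same fixed points. Together with the bound on the index and \cite[Theorem A]{KSZ}, this gives the following.

\begin{corollary}
In each dimension, only finitely many pairs $(\mathbf{k_0},\mathbf b)$ arise from positive monotone Hamiltonian torus spaces with isolated fixed points. Those with a GKM$_3$ action lie in finitely many complex cobordism classes.
\end{corollary}

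\begin{rmk}
Monotonicity is needed, as repeated blow-ups of toric manifolds show. So is a hypothesis on the fixed points: multiply $\C P^1$ by finite covers of the monotone twistor spaces in \cite{FP}. Our constant is not explicit, and we do not bound all Chern numbers for general circle actions.
\end{rmk}

\subsection{From quantum cohomology to the fixed points}
The weights of a circle action are unbounded even on $\C P^n$, and they can have many different orders of magnitude. Theorem \ref{main} follows from three statements which are uniform in the weights. In all of them $\M$ is as in Theorem \ref{main}, with $c_1=[\omega]$. We denote by $h$ the moment map, normalized to vanish at its minimum $P_-$, and we call its critical values \emph{levels}.

\begin{thm}\label{levels}
The number of levels is at most a constant $C_1(n)$.
\end{thm}

An \emph{isotropy submanifold} is a positive dimensional component $Y$ of the fixed set of an element of $S^1$; we allow $Y=\M$. Let $P_Y$ be the minimum of $h$ on $Y$, and $\mu_Y$ the order of the kernel of the action on $Y$. Set $h_Y:=(h-h(P_Y))/\mu_Y$, and let $e_Y(P)$ be the product of the weights of $Y$ at a fixed point $P$.

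For a fixed point $P\ne P_-$, let $\mu(P)$ be the largest absolute value of a negative weight at $P$. Let $Y(P)$ be the component through $P$ of the fixed set of $\Z_{\mu(P)}$, so that $\mu_{Y(P)}=\mu(P)$.

\begin{thm}\label{weights}
There is a constant $C_2(n)$ such that, for every fixed point $P\neq P_-$ and for $Y=Y(P)$,
\[
\text{\rm (1)}\quad h(P)\le C_2(n)\,\mu(P),\qquad\qquad \text{\rm (2)}\quad |e_Y(P)|\le C_2(n)\,e_Y(P_Y).
\]
\end{thm}

\begin{thm}\label{inequality}
There is a constant $C_3(n)$ such that, for every isotropy submanifold $Y$,
\[
\sum_{P\in Y^{S^1}}\frac{e^{-h_Y(P)}}{|e_Y(P)|}\le\frac{C_3(n)}{e_Y(P_Y)}.
\]
\end{thm}

The point of the last theorem is the absolute value: localization formulas only control the corresponding sum with signs.

The main tool is the shift operator, which goes back to Seidel \cite{Se} and to \cite{BMO,Ir}; see \cite{GMP} for monotone manifolds and \cite{TW} for Seidel elements of orbifolds. Shifting by non-integral amounts is suggested by the filtrations of Ritter and \v Zivanovi\'c \cite{RZ}. The use of simultaneous approximation to obtain boundedness is due to Hensley \cite{He} and Lagarias--Ziegler \cite{LZ} in the toric case. The last step in the proof of Theorem \ref{inequality} is a version, independent of the rank, of the Schwarz lemma for variations of Hodge structure \cite{GS}.

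\subsection{Outline of the paper}
Section \ref{background} collects the results that we quote, namely the formal properties of equivariant orbifold Gromov--Witten invariants and two theorems from Hodge theory. It also introduces the shift operators. In Section \ref{quantum} we show that the quantum product of two twisted classes, supported at the minimum and at the maximum, does not vanish. From this we deduce Theorems \ref{levels} and \ref{weights}. In Section \ref{hodge} we prove that the quantum connection is semisimple and deduce Theorem \ref{inequality}. Theorem \ref{main} is proved in Section \ref{count}.

\section{Background}\label{background}

\subsection{Circle actions}
We may assume that the action is effective. Let $w_1(P),\dots,w_n(P)$ be the weights at a fixed point $P$, let $W(P)$ be their sum, and let $\nu(P)$ be the number of negative ones. We write $\nu_Y(P)$ for the same number computed in $Y$. All weights are positive at the minimum $P_-$ and negative at the maximum $P_+$.

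Let $x$ generate $H^2_{S^1}(pt)$. The equivariant first Chern class $\Omega$ restricts to $W(P)x$ at $P$, and $c_1=[\omega]$ gives
\[
h(P)=W(P_-)-W(P).
\]

We write $\{t\}$ for the fractional part of $t\in\R$, and $\|t\|$ for its distance to $\Z$. Let $\M^t$ be the fixed set of $e^{2\pi it}$. We call $t$ \emph{generic} if no $tw_j(P)$ is an integer; then $\M^t=\M^{S^1}$. The \emph{age}
\[
\alpha_P(t):=\sum_{j=1}^n\{tw_j(P)\}\equiv tW(P)\pmod\Z
\]
depends only on the component of $\M^t$ containing $P$. Hence
\begin{equation}\label{congruence}
t\,(h(R)-h(P))\in\Z\quad\text{if $P$ and $R$ lie in the same component of $\M^t$.}
\end{equation}
In particular $h_Y$ is integer valued on $Y^{S^1}$.

By equivariant Morse theory \cite{Ki}, $H^*_{S^1}(Y;\R)$ injects into the equivariant cohomology of $Y^{S^1}$. It has an $\R[x]$-basis $\{\tau_P\}$, where $\tau_P$ has degree $2\nu_Y(P)$, is non-zero at $P$, and vanishes at every other fixed point $R$ with $h(R)\le h(P)$. So a class which vanishes at all fixed points strictly below $P$ restricts at $P$ to a multiple of $x^{\nu_Y(P)}$. The same holds with ``above'' and the number of positive weights.

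\subsection{Quantum cohomology of the quotient by a finite subgroup}
Let $d$ be a common multiple of all the weights, and consider the symplectic orbifold $\mathcal X=[\M/\Z_d]$ with the action of $S^1$. Whenever we use a rational number $t$, we take $d$ so that $t\in\frac1d\Z$. We use the genus zero equivariant Gromov--Witten invariants of closed symplectic orbifolds \cite{CR}, with the degree and divisor axioms, the WDVV equations, and the virtual localization formula (see \cite{CL,Li}).

The equivariant Chen--Ruan cohomology of $\mathcal X$ is
\[
H=\bigoplus_{t\in\frac1d\Z/\Z}H_t,\qquad H_t:=H^*_{S^1}(\M^t;\C).
\]
It is graded by half the cohomological degree plus the age, so all degrees are non-negative.

Over $\C(x)$ it has a basis $\one_{P,t}$, where $\one_{P,t}$ restricts to $1$ at $P$ and to $0$ at the other fixed points. This class has degree $\alpha_P(t)$, and it lies in $H_t$ if $t$ is generic. The Chen--Ruan product of $\one_{P,t}$ and $\one_{R,t'}$ is zero for $P\ne R$, and is a non-zero multiple of $\one_{P,t+t'}$ for $P=R$.

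We weight a curve by $q$ raised to its Chern number, which by monotonicity is a positive element of $\frac1d\Z$ for a non-constant curve. The variables $x$, $q$ and a further variable $z$ have degree one. Set
\[
\cM_t^+:=H_t[z,q^{1/d}],\qquad \cM_t:=\cM_t^+[q^{-1}].
\]
The quantum product $*$ is homogeneous and maps $\cM_t^+\times\cM_{t'}^+$ to $\cM^+_{t+t'}$. The \emph{quantum connection} is $\nabla:=zq\partial_q+\Omega\,*$. Its fundamental solution $J$ is defined by
\[
(Jm,\phi)=(m,\phi)+\sum_{\gamma\neq0}q^{c_1(\gamma)}\Big\langle m,\frac{\phi}{z-\psi}\Big\rangle_{0,2,\gamma},
\]
where $(\cdot,\cdot)$ is the Poincar\'e pairing. We write $J_P(m)$ for the restriction of $Jm$ to $P$. The following properties are standard (see \cite{Gi,Ir}).
\begin{itemize}
\item[(J1)] $J$ is homogeneous of degree zero, $J=\mathrm{id}+O(q^{1/d})$, and $J$ maps $\cM_t^+$ to $H_t((z^{-1}))[[q^{1/d}]]$. The coefficient of each power of $q$ in $J_P(m)$ is a rational function of $x$ and $z$, with poles only at $z=0$ and at $x/z\in\frac1d\Z\setminus\{0\}$.
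\item[(J2)] $J_P(\nabla m)=(zq\partial_q+W(P)x)J_P(m)$.
\item[(J3)] $(J(z)m,J(-z)m')=(m,m')$ for $m,m'\in H$.
\end{itemize}
The position of the poles comes from localization: on a fixed locus, the weight of $\psi$ is $0$ or $dx/k$ with $k\in\Z\setminus\{0\}$.

Finally, a homogeneous class $A\in H$ defines a deformed product $*_u$, obtained by inserting $uA$ any number of times. The variable $u$ has degree $1-\deg A$. The operators $\nabla=zq\partial_q+\Omega\,*_u$ and $\nabla_u:=z\partial_u+A\,*_u$ commute.

\subsection{Shift operators}
For $d=1$ the next result is \cite[Theorem 3.14]{Ir}, and we follow its proof.

\begin{prop}\label{shift}
Let $t,t'\in\frac1d\Z$ and $\delta=t-t'$. There is a bijection $\Sh_{t',t}\colon\cM_t\to\cM_{t'}$ of degree zero such that, for every fixed point $P$,
\begin{equation}\label{shift formula}
J_P(\Sh_{t',t}m)(x,z)=q^{\delta W(P)}\,\Delta_P(x,z)\,J_P(m)(x+\delta z,z).
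\end{equation}
Here, with $w_j=w_j(P)$ and $k$ running over integers,
\[
\Delta_P(x,z):=\prod_{j=1}^n\frac{\prod_{k\le t'w_j}\big(w_jx+(k-t'w_j)z\big)}{\prod_{k\le tw_j}\big(w_jx+(k-t'w_j)z\big)}.
\]
\end{prop}

\begin{proof}
Formula \eqref{shift formula} is compatible with composition, and $J$ is injective. So it suffices to construct a map satisfying it for $\delta=\pm1/d$.

Let $E=[(\M\times S^3)/S^1]$, where $\lambda\in S^1$ acts on $\M$ through $\lambda^{\pm1}$ and on $S^3\subset\C^2$ through $\lambda^d$. This is a Hamiltonian fibration over $\C P^1$ with fiber $\mathcal X$. The given action and the rotation of the base generate an action of a two-torus on $E$. Define $(\Sh m,\phi)$ as the series of two-pointed invariants of $E$ in section classes, weighted by the vertical Chern number. Here $m$ is inserted on the fiber over $\infty$, and $\phi$ on the fiber over $0$. The moduli spaces are compact, so the coefficients are polynomials in $x$ and $z$.

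A fixed stable map consists of a section and of bubble trees in these two fibers. The section passes through a fixed point $P$. It is an orbifold line whose monodromies are prescribed by $t$ and $t'$. Along it the vertical tangent bundle is $\bigoplus_j\mathcal L^{w_j}$, where $\deg\mathcal L=\delta$.

Thus the vertical Chern number of the section is $\delta W(P)$. The weights of $H^0-H^1$ of $\mathcal L^{w_j}$ are the $w_jx+(k-t'w_j)z$ with $k$ between $t'w_j$ and $tw_j$. Together with the gluing factors at the two ends they contribute $\Delta_P$, up to a constant independent of $P$, which we absorb into $\Sh$.

Smoothing the two nodes gives the factors $1/(\pm z-\psi)$. So the trees over $\infty$ sum to $J$, with $x$ replaced by $x+\delta z$. The trees over $0$ sum to the adjoint of $J(-z)$, which is $J^{-1}$ by (J3). This proves \eqref{shift formula}.

The formula shows that $\Sh$ has degree zero and that its exponents of $q$ are bounded below. Hence only finitely many powers of $q$ occur.
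\end{proof}

\subsection{Two results from Hodge theory}

\begin{thm}[Mochizuki]\label{mochizuki}
Let $\cE^+$ be an algebraic vector bundle on $\C^2$ with a flat connection. Suppose that the connection has logarithmic poles along the axes, with nilpotent residues $N_1,N_2$ at the origin, and that it is semisimple as an algebraic connection on $(\C^*)^2$. Then the Jordan type of $a_1N_1+a_2N_2$ is the same for all real $a_1,a_2>0$.
\end{thm}

Indeed, by \cite[Section 1.3.2]{Mo2} a semisimple connection, regular at infinity or not, has a pluriharmonic metric adapted to its Deligne--Malgrange filtration. Near the origin the resulting harmonic bundle is tame and nilpotent, with trivial parabolic structure. By \cite[Theorems 1.1 and 1.5]{Mo1}, the weight filtration of $a_1N_1+a_2N_2$ is then constant.

\begin{thm}[Cattani {\cite[Theorem 4.2]{Ca}}]\label{cattani}
Let $\mathcal A=\bigoplus_{k=0}^{N}\mathcal A^k$ be a commutative graded real algebra with Poincar\'e duality. Suppose that every class in an open convex cone in a subspace of $\mathcal A^1$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations. Then every product of $N-2k$ classes of this cone is an isomorphism $\mathcal A^k\to\mathcal A^{N-k}$.
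\end{thm}

\subsection{Simultaneous approximation}

\begin{lemma}\label{dirichlet}
\begin{enumerate}
\item For $k\ge1$ and $\varepsilon\in(0,1)$ there is $c(k,\varepsilon)>0$ with the following property. For all positive real numbers $a_1,\dots,a_k,T$, the set of $t\in[0,T]$ with $\{ta_i\}<\varepsilon$ for all $i$ has measure at least $c(k,\varepsilon)T$.
\item The proportion of $a\in(\Z/\mu\Z)^\times$ with $\|ag/\mu\|\le\eta$ tends to zero with $\eta$, uniformly in the integers $\mu$ and $g$ with $\mu\nmid g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By scaling we may take $T=1$. Suppose first that the $a_i$ are integers, and that the measure tends to zero along a sequence of vectors $a=(a_1,\dots,a_k)$.

Pass to a subsequence on which, for each $m\in\Z^k$, the number $m\cdot a$ is either eventually zero or eventually non-zero. The vectors $m$ of the first kind form a lattice. Let $G\subset(\R/\Z)^k$ be its annihilator. Comparing Fourier coefficients, we see that the distribution of $ta$ converges to the Haar measure of $G$. The Lie algebra of $G$ eventually contains the positive vector $a$. So $G$ meets the open cube $(0,\varepsilon)^k$, a contradiction.

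For real $a_i$, apply the integer case with $\varepsilon/2$ to the number $1$ and to the non-zero $\lfloor a_i\rfloor$.

(2) Modulo $1$, the number $ag/\mu$ runs evenly through the reduced fractions with some denominator $\mu'\geq2$. The proportion is zero if $\mu'<1/\eta$, and these fractions equidistribute as $\mu'\to\infty$.
\end{proof}

\section{From quantum cohomology to the weights}\label{quantum}

\subsection{Splitting by levels}
Fix a homogeneous class $A$. Let $\Lambda=\C(x)[[z,q^{1/d},u]]$, with maximal ideal $\mathfrak m$, and let $\hM=H\otimes_{\C[x]}\Lambda$. On each quotient $\mathfrak m^k\hM/\mathfrak m^{k+1}\hM$, the operator $\nabla$ acts as the cup product with $\Omega$, whose eigenvalues are the $W(P)x$.

The Fitting decompositions of the spaces $\hM/\mathfrak m^k\hM$ therefore give a decomposition $\hM=\bigoplus_c\hM^c$, indexed by the values $c$ of $W$. The operator $\nabla-cx$ is topologically nilpotent on $\hM^c$ and invertible on the other summands.

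The projections $\pi_c$ commute with $\nabla_u$. They are $\Lambda$-linear, because $\nabla q^{1/d}=q^{1/d}(\nabla+z/d)$. At $u=0$ they have degree zero and preserve the sectors, and modulo $q^{1/d}$ they project onto the fixed points with $W=c$. At $u=z=0$ they are given by multiplication with idempotents.

\begin{lemma}\label{first}
Set $u=0$, let $P$ be a fixed point, and let $c=W(P)$.
\begin{enumerate}
\item We have $J_P=J_P\circ\pi_c$, where $J_P$ is expanded at $z=0$.
\item Let $m\in H_t$ be homogeneous, and let $\beta=\{\deg m-tc\}$. Then $\pi_cm=q^\beta m'$ with $m'\in\hM^c$. The coefficient $\rho_P(m)$ of $q^\beta$ in $J_P(m)$ equals the coefficient of $\one_{P,t}$ in $m'|_{q=0}$.
\item If $\rho_P(m)\ne0$ then, as a function of $x/z$, it has at least $\alpha_P(t)+\beta-\deg m$ finite poles, counted with multiplicity.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $m$ lie in a summand other than $\hM^c$. For every $k$ we can write $m=(\nabla-cx)^km_k$ with $m_k\in\hM$, so that $J_P(m)=(zq\partial_q)^kJ_P(m_k)$. In each order in $q$, the pole of $J_P(m_k)$ at $z=0$ is bounded independently of $k$. Hence $J_P(m)=0$.

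(2) Expand $\pi_cm$ in the elements $\pi_c\one_{R,t}$ with $W(R)=c$. Their degrees are congruent to $tc$ modulo $\Z$, and elements of $\C(x)[[z]]$ contribute integer degrees. So all exponents of $q$ in the coefficients are congruent to $\beta$. Now use (1) and $J=\mathrm{id}+O(q^{1/d})$.

(3) The function $\rho_P(m)$ is homogeneous of degree $e=\deg m-\alpha_P(t)-\beta$. By (2) it is regular at $z=0$. Thus for $z=1$ it is $O(|x|^e)$ at infinity, and it has at least $-e$ poles.
\end{proof}

\subsection{The poles of the fundamental solution}
Let $t$ be generic and $m\in H_t$ homogeneous. For $t_1\in\frac1d\Z$ with $t_1\neq t$, we call a pole along $x=(t-t_1)z$ a \emph{pole at $t_1$}. By (J1), all finite poles of the coefficients of $J_P(m)$ are of this kind.

\begin{lemma}\label{poles}
Let $Y$ be the component of $\M^{t_1}$ through a fixed point $P$, and fix $\beta\geq 0$. For $R\in Y^{S^1}$, let $\kappa(R)$ be the number of weights $w$ of $Y$ at $R$ with $(t_1-t)w>0$. Let $\rho_R$ be the coefficient of
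\[
q^{\beta-(t_1-t)(h(R)-h(P))}
\]
in $J_R(m)$.
\begin{enumerate}
\item The function $\rho_R$ has a pole of order at most $\kappa(R)$ at $t_1$.
\item If the order is exactly $\kappa(R)$ for one $R$, then this holds for all $R$. Here order zero means a finite non-zero value.
\item If $\rho_P$ has a pole at $t_1$, then there is $R\in Y^{S^1}$ with
\[
0<(t_1-t)(h(R)-h(P))\le\beta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Set $z=1$. Let $f$ be the restriction to $Y$ of the coefficient of $q^{\beta+(t-t_1)W(P)}$ in $J(\Sh_{t_1,t}m)$. By (J1) it lies in $\prod_kH^{2k}_{S^1}(Y;\C)$. By \eqref{shift formula}, its restriction to $R$ is the Taylor series of
\[
\Delta_R(x)\,\rho_R(x+t-t_1).
\]
The function $\Delta_R$ vanishes at $x=0$ to order exactly $\kappa(R)$, which proves (1). The degree zero part of $f$ is constant on the connected manifold $Y$, which proves (2).

Suppose there is no $R$ as in (3). Since $J_R(m)$ contains no negative power of $q$, the class $f$ vanishes at all $R$ with $(t_1-t)(h(R)-h(P))>0$. So its restriction to $P$ is divisible by $x^{\kappa(P)}$, and $\rho_P$ has no pole at $t_1$.
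\end{proof}

\subsection{From the minimum and the maximum to the number of levels}
The next proposition may be viewed as a Gromov--Witten analogue of the connectedness principle of Koll\'ar and Shokurov.

\begin{prop}\label{unit}
Let $t\in(0,1)$ be rational and generic. Assume that the classes $A=\one_{P_-,t}$ and $B=\one_{P_+,-t}$ have degrees $\alpha_-,\alpha_+<1/3$. Then $A*B=\gamma q^{\alpha_-+\alpha_+}$ with $\gamma\in\C\setminus\{0\}$. Moreover, for every fixed point $P$,
\[
\{th(P)\}\le\alpha_-+\alpha_+\qquad\text{and}\qquad\rho_P(A)\neq0.
\]
\end{prop}

\begin{proof}
The product lies in $\cM_0^+$ and has degree less than one, so it is of the form $\gamma q^{\alpha_-+\alpha_+}$. Suppose that $\gamma=0$, and deform in the direction $A$.

For $k\ge1$, the coefficient of $u^k$ in $A*_uB$ has degree $(k+1)\alpha_-+\alpha_+-k<0$, so it vanishes. Thus $A*_uB=0$, that is, $\nabla_uB=0$.

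Let $c=W(P_-)$. The space $\hM^c/\mathfrak m\hM^c$ is spanned by the classes $\one_{P_-,t'}$, and Chen--Ruan multiplication by $A$ is invertible on it. So $A\,*_u$ is invertible on $\hM^c/z\hM^c$. Looking at the lowest order in $z$, we see that $\nabla_u$ is injective on $\hM^c$. Hence $\pi_cB=0$, and $J_{P_-}(B)=0$ by Lemma \ref{first}(1).

Now apply Lemma \ref{poles}(2) to $m=B$ at time $-t$, with $t_1=0$, $P=P_+$ and $\beta=0$. We have $\rho_{P_+}=1$ and $\kappa(P_+)=0$. Therefore $J_{P_-}(B)\neq0$. This contradiction shows that $\gamma\neq0$.

Next let $P$ be arbitrary and $c=W(P)$. By Lemma \ref{first}(2), we have $\pi_cA=q^\beta A'$ and $\pi_cB=q^{\beta'}B'$, where
\[
\beta=\{th(P)\},\qquad \beta'\ge0,\qquad \beta+\beta'\equiv\alpha_-+\alpha_+\pmod \Z.
\]
At $u=z=0$ we obtain
\[
q^{\beta+\beta'}A'*B'=\gamma q^{\alpha_-+\alpha_+}\pi_c1.
\]
Since $\pi_c1$ is not divisible by $q^{1/d}$, this forces $\beta+\beta'\le\alpha_-+\alpha_+<1$. By the congruence, equality holds in the first inequality. So $A'*B'=\gamma\pi_c1$. At $q=0$ the product is computed separately at each fixed point. Hence the coefficient of $\one_{P,t}$ in $A'|_{q=0}$ is non-zero, and $\rho_P(A)\ne0$.
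\end{proof}

From now on we set $\varepsilon:=1/(12n)$.

\begin{proof}[Proof of Theorem \ref{levels}]
Let $\mathcal B$ be the set of $t\in(0,1)$ such that $\{t|w|\}<\varepsilon$ for all weights $w$ at $P_-$ and at $P_+$. It is a finite union of intervals, and $|\mathcal B|\ge c(2n,\varepsilon)$ by Lemma \ref{dirichlet}.

For generic rational $t\in\mathcal B$ we have $\alpha_\pm<n\varepsilon$. So Proposition \ref{unit} gives $\|th(P)\|\le1/6$ for every fixed point $P$. By continuity this holds for all $t\in\mathcal B$. Hence
\[
\Big|\int_{\mathcal B}e^{2\pi ith(P)}\,dt\Big|\ge\frac{|\mathcal B|}{2}.
\]
The levels are integers, so by Bessel's inequality there are at most $4/|\mathcal B|$ of them.
\end{proof}

\subsection{A closer look at the weights}

\begin{proof}[Proof of Theorem \ref{weights}(1)]
Write $\mu=\mu(P)$. Consider the list of all positive differences of levels, together with the absolute values of the weights at $P_-$ and $P_+$. By Theorem \ref{levels}, its length is bounded in terms of $n$. Lemma \ref{dirichlet} therefore gives a constant $c=c(n)>0$ and a generic rational number
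\[
t\in[c/\mu,\ \varepsilon/\mu]
\]
such that $\{ta\}<\varepsilon$ for every $a$ in the list.

Let $A=\one_{P_-,t}$ and $\beta=\{th(P)\}<\varepsilon$. By Proposition \ref{unit}, the function $\rho:=\rho_P(A)$ is non-zero. Each negative weight at $P$ contributes at least $1-\varepsilon$ to $\alpha_P(t)$. So
\[
\alpha_P(t)+\beta-\deg A>\nu(P)-2n\varepsilon,
\]
and by Lemma \ref{first}(3) the function $\rho$ has at least $\nu(P)$ poles.

Suppose that it has a pole at $t_1$. By Lemma \ref{poles}(3) and \eqref{congruence}, there is a positive difference of levels $g$ with $t_1g\in\Z$ and $0<|t_1-t|g\le\beta$.

If $t_1>t$, this gives $\{tg\}>1-\varepsilon$, contrary to the choice of $t$. So $t_1<t$. By Lemma \ref{poles}(1), there is then a negative weight $w$ at $P$ with $t_1w\in\Z$. Since $t<1/\mu$, we get $t_1\le0$. Finally $t_1<0$ would give $|t_1-t|g\geq1$. Hence $t_1=0$.

Thus $\rho$ has its only pole at $t_1=0$, where $\kappa(P)=\nu(P)$. Its order is therefore exactly $\kappa(P)$. By Lemma \ref{poles}(2), the coefficient of $q^{\beta-th(P)}$ in $J_{P_-}(A)$ is non-zero. Hence $th(P)\le\beta<1$, and $h(P)\le\mu/c$.
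\end{proof}

\begin{proof}[Proof of Theorem \ref{weights}(2)]
Suppose that $|e_Y(P)|/e_Y(P_Y)\to\infty$ along a sequence of manifolds of dimension $2n$ and fixed points $P$. Write $\mu=\mu(P)$, and consider the following numbers:
\begin{itemize}
\item the weights of $\M$ at $P$ and at $P_Y$;
\item the non-zero differences $g=h(R)-h(P)$, where $R$ is a fixed point.
\end{itemize}
By Theorem \ref{levels} there are boundedly many of them. After passing to a subsequence, their number and $\dim Y$ are constant, and the ratio of the absolute values of any two converges in $[0,\infty]$.

Order the weights of $Y$ at $P$ and at $P_Y$ by absolute value. For some $i$, the ratio of the $i$-th weights tends to infinity in absolute value. Choose a sequence $X$ between these two weights, such that every number $v$ above is either \emph{small}, $|v|/X\to0$, or \emph{large}, $|v|/X\to\infty$. Let $l(P)$ and $l(P_Y)$ count the large weights of $Y$ at the two points. Then
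\begin{equation}\label{large}
l(P)>l(P_Y).
\end{equation}
Moreover $\mu$ is small, since it divides all weights of $Y$.

Choose $a\in(\Z/\mu\Z)^\times$ and $\sigma\in(0,1/X)$ uniformly at random. Set $t_0=a/\mu$ and $t=t_0+\sigma$. Then $Y$ is a component of $\M^{t_0}$. By part (1),
\[
\beta:=\sigma\,(h(P)-h(P_Y))=O(\mu/X)=o(1).
\]
Consider the event that $\|tg\|>\beta$ for every difference $g$ which is large or is not divisible by $\mu$. It has probability $1-o(1)$. For large $g$ this follows from the choice of $\sigma$, and for small $g$ from Lemma \ref{dirichlet}(2). We claim that on this event, for generic $t$,
\begin{equation}\label{ages}
\alpha_P(t)-\alpha_{P_Y}(t)\le\nu_Y(P).
\end{equation}

By continuity we may assume that $t$ is rational. Let $m=\one_{P_Y,t}$, and apply Lemma \ref{poles} with $t_1=t_0$. We have $\kappa(P_Y)=0$, and $J_{P_Y}(m)$ has constant term $1$. So the coefficient of $q^\beta$ in $J_P(m)$ is non-zero, with a pole of order $\nu_Y(P)$ at $t_0$. By \eqref{congruence} we have $\beta=\{\deg m-tW(P)\}$, so this coefficient is $\rho_P(m)$.

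If it has a pole at $t_1$, then Lemma \ref{poles}(3) gives a difference $g$ with $t_1g\in\Z$ and $|(t_1-t)g|\le\beta$. On our event, $g$ must be small and divisible by $\mu$. Then $(t_1-t_0)g$ is an integer of size $o(1)$, so $t_1=t_0$. Hence $\rho_P(m)$ has exactly $\nu_Y(P)$ poles, and Lemma \ref{first}(3) gives \eqref{ages}.

Now take expectations. Up to $o(1)$, the expectation of $\{tw\}$ is as follows.
\begin{itemize}
\item It is $1/2$ if $w$ is large.
\item It is $1/2$ if $w$ is small and $\mu\nmid w$, by Lemma \ref{dirichlet}(2) and the symmetry $a\mapsto-a$.
\item It is $0$ or $1$ if $w$ is small and $\mu\mid w$, according as $w>0$ or $w<0$.
\end{itemize}
The negative weights of $Y$ at $P$ all equal $-\mu$, and there are none at $P_Y$. Therefore the expectation of $\alpha_P(t)-\alpha_{P_Y}(t)$ is
\[
\nu_Y(P)+\tfrac12\big(l(P)-l(P_Y)\big)+o(1).
\]
As ages are bounded by $n$, this contradicts \eqref{large} and \eqref{ages}.
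\end{proof}

\section{From Hodge theory to the fixed points}\label{hodge}

Fix an isotropy submanifold $Y$ of complex dimension $r$, and let $t$ be such that $Y$ is a component of $\M^t$. We set $z=1$ and write $\cM^+=\cM_t^+$ and $\cM=\cM_t$. The operator $\Sh:=\Sh_{t-1,t}$ is a bijection of $\cM$, and $\Sh f(x)=f(x+1)\Sh$ for every polynomial $f$.

\subsection{Semisimplicity}
Let $K=\C(x,q^{1/d})$. We call a $K$-subspace of $\cM\otimes K$ \emph{stable} if it is preserved by $\nabla$ and $\Sh$.

\begin{prop}\label{semisimple}
The space $\cM\otimes K$ is a direct sum of minimal stable subspaces.
\end{prop}

\begin{proof}
Using $\Sh_{0,t}$ we may assume that $t=0$. By homogeneity, only integer powers of $q$ then occur in $\nabla$, $\Sh$ and $J$. Semisimplicity is preserved by the Galois extension $\C(x,q)\subset K$, because the socle descends. So we may work over $\C(x,q)$.

Over $\widehat K=\C(x)((q))$, the map $J$ identifies our space with a sum $\bigoplus_P\mathcal L_P$ of lines. On $\mathcal L_P$ the two operators are
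\[
q\partial_q+W(P)x\qquad\text{and}\qquad f\mapsto q^{W(P)}\Delta_P(x)f(x+1),
\]
where
\[
\Delta_P(x)=\prod_{j}\frac{\prod_{k\le0}(w_jx+k)}{\prod_{k\le w_j}(w_jx+k)}.
\]

Suppose that $\mathcal L_P\cong\mathcal L_R$. The first operator shows that $W(P)=W(R)$, and that the isomorphism is given by some $g\in\C(x)$. The second gives $\Delta_P/\Delta_R=g(x+1)/g(x)$. Hence $\Delta_P$ and $\Delta_R$ have the same divisor modulo $\Z$.

A weight $w$ contributes $-\operatorname{sign}(w)\,[\frac1{w}\Z/\Z]$ to this divisor, and these divisors are independent for distinct $|w|$. So the weights at $P$ and $R$ agree after deleting pairs $\{w,-w\}$, and the number of deleted pairs is the same. Thus $\nu(P)=\nu(R)$. Each pair contributes $\pm x/(x+1)$ to $\Delta$. So $g(x+1)=\pm g(x)$, and $g$ is constant.

It follows that the stable subspaces over $\widehat K$ are exactly the spaces $\bigoplus_\tau U_\tau\otimes\widehat K$. Here $\tau\subset\M^{S^1}$ runs over the isomorphism classes, and $U_\tau$ is any subspace of $\C^\tau$. On each $\C^\tau$, the Hermitian form $\sum_Pv_P\overline{v_P'}/e_\M(P)$ is definite.

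Let $\iota$ be the antilinear involution of $H_0\otimes\C(x,q)$ which acts by $(-1)^k$ on $H^{2k}_{S^1}(\M;\R)$ and sends $q$ to $-q$. By (J3), homogeneity and localization,
\[
\int_\M m\,\iota(m')=\sum_P\frac{J_P(m)(x,q)\;\overline{J_P(m')}(-x,-q)}{e_\M(P)\,x^n},
\]
where the bar conjugates coefficients. The orthogonal complement of a stable subspace for this pairing is defined over $\C(x,q)$. It corresponds to the spaces $U_\tau^\perp$, so it is a stable complement.
\end{proof}

We turn this difference operator into a second differential operator. For $c\in\R$, let $\omega_c\in H^2_{S^1}(Y;\R)$ be the linear combination of $\Omega$ and $x$ which restricts to $(c-h_Y(P))x$ at each $P\in Y^{S^1}$. Put $c_0=(h(P_+)-h(P_Y))/\mu_Y$, so that $c_0\ge\max h_Y$.

\begin{prop}\label{jordan}
Let $L>|W(P_+)|$ be an integer. The Jordan type of multiplication by $\omega_c$ on $H^*_{S^1}(Y;\R)/(x^L)$ is the same for all $c>c_0$.
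\end{prop}

\begin{proof}
Put $\nabla'=\nabla-W(P_+)x$ and $\Sh'=q^{-W(P_+)}\Sh$. By \eqref{shift formula} these operators commute, and $\Sh'$ preserves $\cM^+$ and raises degrees by at most $|W(P_+)|$. Define the operator
\[
y:=x^L(\Sh')^{-1}.
\]
It commutes with $q^{1/d}$ and $\nabla'$, and $[x,y]=y$. Let $\cE^+=\sum_{k\ge0}y^k\cM^+$. This is a module over $\C[q^{1/d},y]$. It has a flat logarithmic connection, in which $q\partial_q$ acts as $\nabla'$ and $y\partial_y$ acts as $x$.

\medskip
\emph{Step 1: the residues.} Let $\{e_i\}$ be a homogeneous $\C[x]$-basis of $H_t$. We claim that the $x^je_i$ with $0\le j<L$ form a basis of $\cE^+$.

They generate by induction on the degree, since $x^Lm=y\,\Sh'm$ and $L>|W(P_+)|$. For independence, suppose that $\sum_ky^km_k=0$, with each $m_k$ in their $\C[q^{1/d}]$-span. Then $m_0\in y\cM=x^L\cM$, so $m_0=0$. As $y$ is injective, we can repeat the argument.

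Hence $\cE^+$ is a vector bundle on $\C^2$, with fiber $H_t/(x^L)$ at the origin. Up to positive factors, the residues there are the nilpotent operators of multiplication by $\Omega-W(P_+)x$ and by $x$.

\medskip
\emph{Step 2: semisimplicity.} Write $\cM\otimes K=\bigoplus_i\mathcal N_i$ as in Proposition \ref{semisimple}, and let $\cM_i=\cM\cap\mathcal N_i$. We use the following observation.

\smallskip
\emph{Let $\cM'$ be $\cM$ or one of the $\cM_i$. Let $\cM''\subset\cM'$ be a $\C[x,q^{\pm1/d}]$-submodule of the same rank, preserved by $\nabla'$ and $\Sh'$. Then $\cM''=\cM'$.}
\smallskip

Indeed, the annihilator of $\cM'/\cM''$ is a non-zero ideal preserved by $q\partial_q$. So it contains a non-zero polynomial $f(x)$. Since $\Sh'\cM'=\cM'$, it also contains $f(x+k)$ for all $k\geq0$, and hence it contains $1$.

In particular $\cM=\bigoplus_i\cM_i$. The restriction of $\cE^+$ to $(\C^*)^2$ is therefore $\bigoplus_i\cE_i$, where $\cE_i=\bigcup_ky^{-k}\cM_i$. A non-zero subconnection $\mathcal F\subset\cE_i$ is preserved by $\nabla'$ and by $\Sh'=y^{-1}x^L$. So it spans $\mathcal N_i$. The observation gives $\mathcal F\cap\cM_i=\cM_i$, whence $\mathcal F=\cE_i$. Thus each $\cE_i$ is simple.

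\medskip
\emph{Step 3.} On $Y$ we have $\mu_Y\omega_c=\Omega-W(P_+)x+\mu_Y(c-c_0)x$. By Theorem \ref{mochizuki}, the rank of each power of the right-hand side on $H_t/(x^L)$ is independent of $c>c_0$. It is the sum of the ranks over the components of $\M^t$. Each of these is lower semicontinuous in $c$, so each is constant.
\end{proof}

\subsection{Positivity}
Let $V$ be the space of real functions on $Y^{S^1}$. Setting $x=1$ identifies $H^{2k}_{S^1}(Y;\R)$ with the subspace $V_k\subset V$ spanned by the $\tau_P$ with $\nu_Y(P)\le k$. The space $V_0$ consists of the constants, $V_r=V$, and $h_YV_k\subset V_{k+1}$.

For a positive function $\phi\in V$, put
\[
\cQ_\phi(f,g):=\sum_{P\in Y^{S^1}}\frac{\phi(P)f(P)g(P)}{e_Y(P)}.
\]
We call $\phi$ \emph{polarizing} if, for every $k$, the form $\cQ_\phi$ is non-degenerate on $V_k$ and $(-1)^k\cQ_\phi$ is positive definite on $V_k\cap V_{k-1}^\perp$. We abbreviate $\cQ_s:=\cQ_{e^{-sh_Y}}$.

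\begin{prop}\label{positivity}
The function $e^{-sh_Y}$ is polarizing for every $s>0$.
\end{prop}

\begin{proof}
\emph{Step 1: polynomial weights.} Let $\phi$ be $(c_0+1-h_Y)^E$ or $e^{-Eh_Y}$. As $E\to\infty$, the Gram matrix of the vectors $\phi(P)^{-1/2}\tau_P$ tends to a diagonal matrix with signs $(-1)^{\nu_Y(P)}$. So $\phi$ is polarizing for large $E$.

The algebra $\mathcal A=H^*_{S^1}(Y;\R)/(x^L)$ is the cohomology of $Y\times_{S^1}S^{2L-1}$. It has Poincar\'e duality, with top degree $N=r+L-1$. For large $L$ and $k\le N/2$, we have $\mathcal A^k=V_k$. By localization, the Lefschetz form of $\omega_c$ on $\mathcal A^k$ is $\cQ_\phi$ with $\phi=(c-h_Y)^{N-2k}$.

Take $L$ large and $c=c_0+1$. By the first paragraph, this form is non-degenerate, of signature $\sum_{j\le k}(-1)^j\dim(V_j/V_{j-1})$. (For $k\ge r$ it is diagonal, and this is clear.) These statements are the hard Lefschetz theorem and the Hodge--Riemann relations for $\omega_{c_0+1}$.

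By Proposition \ref{jordan}, the hard Lefschetz theorem holds for all $\omega_c$ with $c>c_0$. By continuity, so do the Hodge--Riemann relations. Now apply Theorem \ref{cattani}, choosing $L$ according to $k$. For all large $E$ and all $c_1,\dots,c_E>c_0$, the weight
\[
\phi=\prod_{i=1}^E(1-h_Y/c_i)
\]
gives a form which is non-degenerate on every $V_k$. By continuity in the $c_i$, it is polarizing. Letting $c_i=E/s$ for all $i$, or for all but one, we find that
\begin{equation}\label{limits}
e^{-sh_Y}\quad\text{and}\quad e^{-sh_Y}(1-h_Y/c)\qquad(s>0,\ c>c_0)
\end{equation}
are limits of polarizing weights.

\medskip
\emph{Step 2: strictness.} Assume by induction that $\cQ_s$ is non-degenerate on $V_{k-1}$ for all $s>0$. By Step 1, the form $(-1)^k\cQ_s$ is semipositive on $V_k\cap V_{k-1}^\perp$.

Fix a non-zero class in $V_k/V_{k-1}$, and let $v=v(s)$ be its lift orthogonal to $V_{k-1}$. Put $g(s)=(-1)^k\cQ_s(v,v)\ge0$. This function is real analytic and positive for large $s$, and $g'=-(-1)^k\cQ_s(h_Yv,v)$.

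Work near a point $s_0>0$, and let $\phi$ be the second weight in \eqref{limits}. Take $c$ so large that $\cQ_\phi$ is non-degenerate on $V_{k-1}$. We have $(-1)^k\cQ_\phi(v,v)=g+g'/c$. For $f\in V_{k-1}$, the Cauchy--Schwarz inequality for the semipositive form gives
\[
\cQ_\phi(v,f)=-\cQ_s(v,h_Yf)/c=O(\sqrt g).
\]
So the value of $(-1)^k\cQ_\phi$ on the lift which is $\cQ_\phi$-orthogonal to $V_{k-1}$ is $g'/c+O(g)$. By Step 1 this is non-negative. Thus $g'\ge-Cg$ near $s_0$, for some constant $C$.

If $g(s_0)=0$, then $g$ vanishes just to the left of $s_0$, and hence everywhere. This is impossible, so $g>0$.
\end{proof}

\subsection{A Schwarz lemma}

\begin{proof}[Proof of Theorem \ref{inequality}]
For $s>0$, let $V^k=V_k\cap V_{k-1}^\perp$ with respect to $\cQ_s$. Give $V$ the scalar product $\langle\cdot,\cdot\rangle$, with norm $|\cdot|_s$, for which the $V^k$ are orthogonal and which equals $(-1)^k\cQ_s$ on $V^k$. Multiplication by $h_Y$ is $\cQ_s$-symmetric and maps $V_k$ to $V_{k+1}$. So
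\[
h_Y=\theta+D-\theta^*,
\]
where $\theta V^k\subset V^{k+1}$, and $D$ is self-adjoint and preserves each $V^k$.

\medskip
\emph{Step 1: the differential equations.} We have $\cQ_s'=-\cQ_s(h_Y\cdot,\cdot)$. Differentiating the orthogonality relations, we find that the components $v_k\in V^k$ of a constant vector satisfy
\begin{equation}\label{components}
v_k'=\theta^*v_{k+1}-\theta^*v_k.
\end{equation}
Identify $V^k$ with $V_k/V_{k-1}$. Then $\theta$ does not depend on $s$. For constant classes $v,w\in V_k/V_{k-1}$, differentiating $\cQ_s(v,w)$ and $\cQ_s(h_Yv,w)$ gives
\begin{equation}\label{toda}
\frac{d}{ds}\langle v,w\rangle=-\langle Dv,w\rangle,\qquad D'=\theta^*\theta-\theta\theta^*.
\end{equation}

Multiplication by $e^{-sh_Y/2}$ is an isometry from $\cQ_s$ to $\cQ_0$, and it commutes with $h_Y$. Since $h_Y$ is integer valued, it maps $e^{sh_Y(P)/2}\tau_P$ to a fixed non-zero function supported at $P$, up to an error $O(e^{-s/2})$. Hence, as $s\to\infty$,
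\begin{equation}\label{asymptotics}
\|\theta\|=O(e^{-s/2}),\qquad D|_{V^0}\to0,\qquad |e^{sh_Y/2}v|_s^2\to\sum_P\frac{v(P)^2}{|e_Y(P)|}.
\end{equation}

\medskip
\emph{Step 2: a bound for $\theta$.} Let $a_k(s)$ be the square of the operator norm of $\theta\colon V^{k-1}\to V^k$, and put $a_0=a_{r+1}=0$. For $s>1/2$ let
\[
\Psi(s)=\frac{1}{16\sinh^2\big((s-1/2)/4\big)},\qquad m_k=k(r+1-k).
\]
Then $(\log\Psi)''=2\Psi$ and $2m_k-m_{k-1}-m_{k+1}=2$. We claim that $a_k\le m_k\Psi$.

The ratios $a_k/(m_k\Psi)$, for $1\le k\le r$, tend to zero at both ends of $(1/2,\infty)$, by \eqref{asymptotics}. If the claim fails, they attain a maximum $\Theta>1$ at some $k$ and $s_0$.

At $s_0$ choose unit vectors $v\in V^{k-1}$ and $w\in V^k$ with $\theta v=\sqrt{a_k}\,w$. Then $\theta^*w=\sqrt{a_k}\,v$. Extend them by $v'=Dv/2$ and $w'=Dw/2$, so that they remain unit vectors. The function $\varphi=\langle\theta v,w\rangle$ satisfies $\varphi^2\le a_k$, with equality at $s_0$. By \eqref{toda},
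\[
\varphi'=\tfrac12\langle[\theta,D]v,w\rangle,\qquad
\varphi''=\tfrac12\langle[\theta,D']v,w\rangle+\tfrac14\langle[[\theta,D],D]v,w\rangle.
\]
At $s_0$ we have
\[
\langle[\theta,D']v,w\rangle=\varphi\,\big(\langle D'v,v\rangle-\langle D'w,w\rangle\big)\ge\varphi\,(2a_k-a_{k-1}-a_{k+1}).
\]
Splitting $Dv$ and $Dw$ into components parallel and orthogonal to $v$ and $w$, we also get
\begin{align*}
\langle[[\theta,D],D]v,w\rangle&=\varphi\,(|Dv|^2+|Dw|^2)-2\langle\theta Dv,Dw\rangle\\
&\ge\varphi\,\big(\langle Dv,v\rangle-\langle Dw,w\rangle\big)^2=4(\varphi')^2/\varphi.
\end{align*}
Therefore, at $s_0$,
\[
(\log\varphi^2)''\ge2a_k-a_{k-1}-a_{k+1}\ge2\Theta\Psi>(\log\Psi)''.
\]
But $\varphi^2/\Psi$ has a local maximum at $s_0$. This contradiction proves the claim. In particular $\int_1^\infty\|\theta\|\,ds\le I(n)$, where $I(n)$ depends only on $n$.

\medskip
\emph{Step 3: conclusion.} Let $v(s)=e^{(s-1)h_Y/2}\in V$, so that $v(1)=1$. From \eqref{components} and $\langle h_Yv,v\rangle=\langle Dv,v\rangle$ we obtain
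\[
\frac{d}{ds}|v|_s^2=2\langle\theta^*v,v\rangle\le2\|\theta\|\,|v|_s^2.
\]
Integrating from $1$ to $\infty$ and using \eqref{asymptotics} gives
\[
\sum_{P\in Y^{S^1}}\frac{e^{-h_Y(P)}}{|e_Y(P)|}\le e^{2I(n)}\,\cQ_1(1,1).
\]
On the line $V^0$ we have $D'=\theta^*\theta\ge0$ and $D\to0$, so $D\le0$. By \eqref{toda}, the function $\cQ_s(1,1)$ is non-decreasing. Its limit is $1/e_Y(P_Y)$, and the theorem follows.
\end{proof}

\section{From the levels to the Betti numbers}\label{count}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P\ne P_-$ be a fixed point and $Y=Y(P)$. By Theorem \ref{weights} we have $h_Y(P)\le C_2$ and $|e_Y(P)|\le C_2\,e_Y(P_Y)$. So the term of $P$ in Theorem \ref{inequality} is at least
\[
\frac{e^{-C_2}}{C_2\,e_Y(P_Y)}.
\]
Hence each isotropy submanifold is of the form $Y(P)$ for at most $C_4:=C_2e^{C_2}C_3$ fixed points $P$.

An isotropy submanifold $Y$ is determined by $P_Y$ together with its set of weights there. Indeed, these weights have greatest common divisor $\mu_Y$, and $Y$ is the component of $\M^{1/\mu_Y}$ through $P_Y$. So each fixed point is the minimum of at most $2^n$ isotropy submanifolds.

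Finally, $P$ has a negative weight in $Y(P)$, so the minimum of $Y(P)$ lies on a strictly lower level than $P$. Let $\chi_i$ be the number of fixed points on the lowest $i$ levels. We have shown that
\[
\chi_1=1,\qquad\chi_{i+1}\le(1+2^nC_4)\,\chi_i.
\]
By Theorem \ref{levels} there are at most $C_1$ levels. Therefore $|\M^{S^1}|\le(1+2^nC_4)^{C_1}$, a number which depends only on $n$.
\end{proof}

\end{document}
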